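\documentclass[oneside]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\prk}{prk}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Bias and rank of Gaussian polynomials and effective superconvergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A two-sided estimate is established for the characteristic function of a multilinear form in independent Gaussian vectors, in terms of the distances from the form to the forms of bounded partition rank. The estimate holds at every frequency, is independent of the dimensions and is linear in the rank. Its proof is organized around a hidden log-concavity, which appears after complexification and produces a monotone ``soft'' rank. An application to polynomials of any degree yields an inverse theorem for anti-concentration with linear bounds and a sharpened Carbery--Wright inequality. In another direction, the optimal rate in the superconvergence phenomenon on Wiener chaos is determined.
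\end{abstract}
\maketitle

\section{Introduction}

\subsection{Bias and rank of Gaussian multilinear forms}

Let $T$ be a $d$-linear form on $\R^{n_1}\times\cdots\times\R^{n_d}$, where $d\geq2$, and denote by $\|T\|$ the Euclidean norm of its array of coefficients. If $X_1,\dots,X_d$ are independent standard Gaussian vectors, then the \emph{bias} $\E e^{iT(X_1,\dots,X_d)}$ lies in $]0,1]$ and we set
\[
a(T):=-\log\E e^{iT(X_1,\dots,X_d)}.
\]
Thus $t\mapsto e^{-a(tT)}$ is the characteristic function of $T(X_1,\dots,X_d)$. When $d=2$,
\begin{equation}\label{eq:matrix}
a(T)=\frac12\sum_k\log(1+\sigma_k^2),
\end{equation}
where the $\sigma_k$ are the singular values of $T$. The decay of the characteristic function is then known at all frequencies, in terms of how well $T$ is approximated by matrices of low rank. The problem considered here is to find a substitute for formula \ref{eq:matrix} when $d\geq3$.

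The relevant notion of rank is the \emph{partition rank} $\prk T$ \cite{na}. This is the least number of terms needed to write $T$ as a sum of products $U(x_I)U'(x_{I^c})$ of multilinear forms in complementary non-empty sets of variables. For $k=0,1,\dots$ set
\[
\delta_k(T):=\inf\{\|T-S\|:\ \prk S\leq k\}.
\]
Over a finite field the negative logarithm of the bias is, up to normalization, the analytic rank of Gowers--Wolf \cite{g-w}. Its comparison with the partition rank has been studied extensively. Polynomial bounds were obtained in \cite{ja,mi}, linear bounds over large fields in \cite{c-m} and quasi-linear bounds in \cite{m-z}. In characteristic zero there are linear bounds for exact ranks, going back to Schmidt \cite{sc} (see also \cite{b-l}).

However, an exact rank only governs the limit $t\to\infty$ for a fixed $T$, with constants depending on $T$ and on the dimensions. Applications in probability call for uniformity in $T$, $t$ and the dimensions. The uniform inverse theorem in this setting is due to Kane \cite{ka}. It loses a power of the frequency, and the resulting decompositions have size of Ackermann type. The following result gives linear bounds, in both directions, with no loss in the frequency.

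\begin{thm}\label{thm:main}
There exist positive constants $c_d$ and $C_d$, only depending on $d$, such that for every real $d$-linear form $T$
\[
c_d\sum_{k\geq0}\log^+\frac{\delta_k(T)}{C_d(k+1)^{d^2}}\ \leq\ a(T)\ \leq\ C_d\sum_{k\geq0}\log\left(1+\delta_k(T)^2\right).
\]
\end{thm}

In contrast to the case of finite fields, the upper bound is not formal. The terms in a decomposition of a form of low rank may be much larger than their sum.

\subsection{Application to anti-concentration}

The \emph{strength} of a homogeneous polynomial $P$ of degree $d$ is the least number of products of two homogeneous polynomials of positive degree whose sum is $P$. We use the norm $\|P\|:=\|D^dP\|/\sqrt{d!}$. If $X$ is a standard Gaussian vector, this is the $L^2$-norm of the component of $P(X)$ in the $d$th Wiener chaos. Given a polynomial $f$ of degree $d$, denote by $\Delta_k(f)$ the distance from its leading homogeneous part to the polynomials of strength at most $k$.

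\begin{cor}\label{cor:main}
There exist positive constants $c_d$ and $C_d$ with the following property. Let $f$ be a real polynomial of degree $d$ on $\R^n$, assume that $\Delta_k(f)>0$ and set $L:=C_d(k+1)^{d^2}/\Delta_k(f)$. Then, for all $t\neq0$ and $\epsilon>0$,
\begin{equation}\label{eq:cor}
\left|\E e^{itf(X)}\right|\leq\left(L/|t|\right)^{c_d(k+1)},\qquad
\PP\left(|\nabla f(X)|\leq\epsilon\right)\leq2(L\epsilon)^{c_d(k+1)}.
\end{equation}
If $c_d(k+1)\geq m+2$, then $f(X)$ has a density of class $C^m$ whose $m$th derivative is bounded by $L^{m+1}$.
\end{cor}

In particular, there is an integer $k_d$ such that
\begin{equation}\label{eq:cw}
\sup_{y\in\R}\PP\left(|f(X)-y|\leq\epsilon\right)\leq C_d\,\frac{\epsilon}{\Delta_{k_d}(f)}.
\end{equation}
The Carbery--Wright inequality \cite{c-w}, which applies to all polynomials, only gives the power $\epsilon^{1/d}$. For $d=2$ a bound linear in $\epsilon$ was obtained by Kwan--Sah--Sauermann--Sawhney \cite{ksss}, under an optimal assumption on the rank. The inequality \ref{eq:cw} gives such a bound in all degrees, but the constant $k_d$ is not optimized.

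\subsubsection{Relations to Kane's structure theorem}

The analytic core of \cite{ka} is the following statement. If $\|f\|_{L^2}\leq1$ and $\PP(|\nabla f|\leq\epsilon)\geq\epsilon^N$, then $\Delta_k(f)=O(\epsilon^{1-\theta})$ for some $k=k(d,N,\theta)$. For $N\geq1$ and $\theta\in]0,1[$ the second inequality in formula \ref{eq:cor} gives this with
\[
k\leq C_dN/\theta,
\]
and with an implied constant that is polynomial in $N/\theta$. On the other hand, Kane also controls the norms of the factors, which he needs in order to iterate. No such control is proved here. Accordingly, no new bound is claimed for his full ``diffuse'' decomposition.

\subsection{Proof of Theorem \ref{thm:main} via log-concavity and soft rank}

The starting point is an idea from Berman's work \cite{be} on Fano varieties. After lifting to a cone, the distribution function of a plurisubharmonic function becomes log-concave, by Berndtsson's complex Pr\'ekopa theorem \cite{bern}. This yields dimension-free bounds relating the logarithmic derivative of a partition function to its critical exponent.

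Here the Gaussian variables are complexified, so that the cone is $\C^N$, and the plurisubharmonic function is $\log|F|^2$, where
\[
F(z_1,\dots,z_{d-1}):=T(z_1,\dots,z_{d-1},\cdot).
\]
The logarithmic derivative in question is
\[
r(T):=\frac{\E\,|F(Z)|^2e^{-|F(Z)|^2}}{\E\,e^{-|F(Z)|^2}},
\]
where $Z=(Z_1,\dots,Z_{d-1})$ is a standard complex Gaussian vector. We call $r(T)$ the \emph{soft rank}, since it equals $\sum\sigma_k^2/(1+\sigma_k^2)$ when $d=2$. Denote by $\delta_k^{\C}$ the analog of $\delta_k$ for complex forms.

\begin{thm}\label{thm:soft}
Let $T$ be a complex $d$-linear form.
\begin{enumerate}
\item The function $\lambda\mapsto r(\lambda T)$ is increasing on $[0,\infty[$, and $r(T)\leq4k+10\,\delta^{\C}_k(T)^2$ for all $k\geq0$.
\item If $k$ is an integer such that $k\geq4d\,r(T)+1$, then $\delta^{\C}_{2^{d-1}k}(T)\leq C_dk^{d^2}$.
\end{enumerate}
\end{thm}

The first item is deduced from the log-concavity. The second one uses plurisubharmonicity in a different way. It is a quantitative version of the algebraic argument in \cite{c-m,m-z}, in which a rational rank decomposition is repeatedly differentiated. The exact vanishing used there is replaced by a dimension-free bound of Poincar\'e--Lelong type. Theorem \ref{thm:main} follows by integrating the soft rank over all scales.

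\subsection{Effective superconvergence on Wiener chaos}

By the fourth moment theorem \cite{n-p}, a normalized sequence in a fixed Wiener chaos converges to a Gaussian as soon as its fourth moments tend to $3$. Herry--Malicet--Poly \cite{h-m-p} discovered that the densities then become arbitrarily smooth, a phenomenon known as superconvergence. As far as we know, the rate at which the smoothness increases has not been determined when $d\geq3$.

\begin{thm}\label{thm:super}
Let $f$ be a real polynomial of degree $d\geq2$ and denote by $f_d$ the component of $f(X)$ in the $d$th Wiener chaos. Assume that $\E f_d^2=1$ and set $\kappa:=\E f_d^4-3$. Then
\[
\left|\E e^{itf(X)}\right|\leq(1+\kappa t^2)^{-c_d/\kappa},\qquad c_d:=\frac1{16(4d)^d}.
\]
In particular, $f(X)$ has a density of class $C^m$ whenever $m+1<2c_d/\kappa$.
\end{thm}

Apart from the value of $c_d$ the bound is optimal, for all $t$ and all degrees (Section \ref{sec:sharp}).

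\section{Preliminaries}

The symbols $c_d$ and $C_d$ denote positive constants that only depend on $d$, not necessarily the same at each occurrence. The norm $\|\cdot\|$ of a matrix or tensor is the Hilbert--Schmidt norm.

\subsection{The real setup}

The following is a Gaussian counterpart of Lovett's correlation inequality over finite fields \cite{lo}.

\begin{lem}\label{lem:corr}
Let $F_1,\dots,F_m$ be multilinear maps from $\R^{n_1}\times\cdots\times\R^{n_p}$ to Euclidean spaces. Then
\[
\E\prod_ie^{-|F_i(X_1,\dots,X_p)|^2}\geq\prod_i\E e^{-|F_i(X_1,\dots,X_p)|^2}.
\]
\end{lem}

\begin{proof}
For positive semi-definite matrices, $\det(1+A+B)\leq\det(1+A)\det(1+B)$. Hence $\E\prod g_i(X_j)\geq\prod\E g_i(X_j)$ if each $g_i$ is of the form $e^{-Q}$, for a non-negative quadratic form $Q$. By Fubini's theorem the same holds if each $g_i$ is an average of such functions.

The integral of $e^{-|F_i|^2}$ over $X_1,\dots,X_{j-1}$ is such an average, as a function of the $j$th variable. The lemma thus follows by integrating one variable at a time.
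\end{proof}

\begin{lem}\label{lem:basic}
The functional $a$ has the following properties.
\begin{enumerate}
\item $a(\theta T)$ is increasing and $a(\theta T)/\theta^2$ is decreasing in $\theta>0$.
\item Restricting the variables to linear subspaces does not increase $a$.
\item $a(T_1+\cdots+T_m)\leq\sum_ia(\sqrt m\,T_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
Integrating out any one of the variables gives
\[
a(T)=-\log\E\exp\left(-\tfrac12|T(X_1,\dots,\cdot,\dots,X_d)|^2\right).
\]
The first item then follows from Jensen's inequality. For the second, leave open the variable to be restricted and note that the norm of a linear functional does not increase under restriction. The third follows from $|\sum F_i|^2\leq m\sum|F_i|^2$ and Lemma \ref{lem:corr}.
\end{proof}

Polynomials are reduced to multilinear forms by Weyl differencing.

\begin{lem}\label{lem:weyl}
If $f$ is a real polynomial of degree $d$, then $|\E e^{if(X)}|\leq\exp\left(-d^{-d}a(D^df)\right)$.
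\end{lem}

\begin{proof}
Write $X=d^{-1/2}(X_1+\cdots+X_d)$. Applying the Cauchy--Schwarz inequality once in each variable gives
\[
|\E e^{if(X)}|^{2^d}\leq\E\exp\Big(i\sum_{\omega\in\{0,1\}^d}(-1)^{|\omega|}f\big(d^{-1/2}\textstyle\sum_jX_j^{\omega_j}\big)\Big),
\]
where all the $X_j^0,X_j^1$ are independent standard Gaussian vectors. The alternating sum equals $d^{-d/2}D^df(X_1^0-X_1^1,\dots,X_d^0-X_d^1)$. Hence the right-hand side is $\exp(-a((2/d)^{d/2}D^df))$. Since $2/d\leq1$, we conclude by Lemma \ref{lem:basic}(1).
\end{proof}

\subsection{The complex setup}\label{sec:complex}

A standard complex Gaussian vector has density proportional to $e^{-|z|^2}$. For a complex $d$-linear form $T$ set
\[
\Psi(T):=-\log\E e^{2i\operatorname{Re}T(Z_1,\dots,Z_d)}=-\log\E e^{-|F(Z)|^2}.
\]
Then $\Psi(T)=a(\tilde T)$, where $\tilde T:=2^{1-d/2}\operatorname{Re}T$ is viewed as a real form on $\prod\R^{2n_j}$. In particular, Lemma \ref{lem:basic}(3) also holds for $\Psi$. Differentiating under the integral sign gives
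\begin{equation}\label{eq:slope}
\frac{d}{ds}\Psi(e^{s/2}T)=r(e^{s/2}T),\qquad\Psi(T)=\int_{-\infty}^0r(e^{s/2}T)\,ds.
\end{equation}

\begin{lem}\label{lem:compare}
If $T$ is real, then
\[
2^{2-d}a(T)\leq\Psi(T)\leq2^da(T),\qquad\delta_{2k}(T)\leq\delta_k^{\C}(T)\leq\delta_k(T).
\]
\end{lem}

\begin{proof}
The restriction of $\tilde T$ to the real parts of the variables is $2^{1-d/2}T$. By Lemma \ref{lem:basic}, this gives the first inequality.

Next, $\operatorname{Re}T$ is a sum of $2^{d-1}$ copies of $\pm T$, each evaluated at the real or the imaginary part of each variable. Hence $\Psi(T)\leq2^{d-1}a(\sqrt2T)\leq2^da(T)$.

Finally, taking the real part of the coefficients of a complex approximant at most doubles its partition rank and does not increase its distance to $T$.
\end{proof}

Denote by $\nu$ the probability measure with density proportional to $e^{-|F(z)|^2-|z|^2}$, where $z=(z_1,\dots,z_{d-1})$. For $j\leq d-1$ write $F=M_jz_j$, where the matrix $M_j$ does not depend on $z_j$. Under $\nu$, conditionally on the other variables, $z_j$ is a centered Gaussian vector with covariance
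\[
\Sigma_j:=(1+M_j^*M_j)^{-1}.
\]
The conditional expectation of $|F|^2$ is thus $\tr(1-\Sigma_j)$. Hence
\begin{equation}\label{eq:trace}
r(T)=\int|F|^2\,d\nu=\int\tr(1-\Sigma_j)\,d\nu,\qquad j=1,\dots,d-1.
\end{equation}

\section{Log-concavity}

In this section we prove the first item of Theorem \ref{thm:soft}.

\subsection{Preparations}

We use the following theorem of Berndtsson \cite{bern}. If $\phi(\tau,z)$ is plurisubharmonic on $\C\times\C^N$ and $\phi(\tau,e^{i\theta}z)=\phi(\tau,z)$ for all real $\theta$, then $-\log\int e^{-\phi(\tau,z)}dz$ is subharmonic in $\tau$. The next statement is essentially the case of projective space in \cite[Prop 3.2]{be}; see also \cite{b-b}.

\begin{prop}\label{prop:lc}
If $T\neq0$, then $V(t):=\PP\left(\log|F(Z)|^2\leq t\right)$ is log-concave on $\R$. As a consequence, $s\mapsto\Psi(e^{s/2}T)$ is convex, i.e. $\lambda\mapsto r(\lambda T)$ is increasing.
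\end{prop}

\begin{proof}
The function $\psi:=\log|F|^2$ is plurisubharmonic. It is invariant under $z\mapsto e^{i\theta}z$, since $F$ is homogeneous. Apply Berndtsson's theorem to $|z|^2+p\max\{\psi(z)-\operatorname{Re}\tau,0\}$ and let $p\to\infty$. This shows that $V$ is log-concave. Next,
\[
e^{-\Psi(e^{s/2}T)}=\E\exp(-e^{s+\psi})=\int_\R V(t-s)\,e^{t-e^t}dt,
\]
which is log-concave in $s$ by Pr\'ekopa's theorem \cite{pr}.
\end{proof}

The monotonicity transfers information from infinite frequency to every finite frequency. This removes all dependence on the size of the terms in a decomposition.

\begin{lem}\label{lem:rank}
For every complex form $S$ we have $r(S)\leq\prk S$.
\end{lem}

\begin{proof}
First assume that $S=U(z_I)U'(z_{I^c})$. Fix all variables except one in $I$ and one in $I^c$. What remains is a bilinear form of rank one, whose squared norm $\sigma^2$ has expectation $\|S\|^2$. Hence
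\[
e^{-\Psi(S)}=\E(1+\sigma^2)^{-1}\geq(1+\|S\|^2)^{-1}.
\]
If $S$ is a sum of $k$ such terms, Lemma \ref{lem:basic}(3) then gives $\Psi(\lambda S)\leq k\log\lambda^2+O(1)$ as $\lambda\to\infty$. On the other hand, $\Psi(\lambda S)\geq r(S)\log\lambda^2$ for $\lambda\geq1$, by Proposition \ref{prop:lc} and formula \ref{eq:slope}.
\end{proof}

\begin{lem}\label{lem:stable}
For complex forms $T$ and $H$,
\[
\Psi(T+H)\leq\Psi(T)+2\sqrt{r(T)}\,\|H\|+\|H\|^2.
\]
\end{lem}

\begin{proof}
Let $F_H$ be the map associated to $H$. By Lemma \ref{lem:corr}, $\int e^{-\epsilon|F_H|^2}d\nu\geq\E e^{-\epsilon|F_H|^2}$ for $\epsilon\geq0$. Differentiating at $\epsilon=0$ gives $\int|F_H|^2d\nu\leq\|H\|^2$. By Jensen's inequality,
\[
\Psi(T+H)-\Psi(T)=-\log\int e^{|F|^2-|F+F_H|^2}d\nu\leq\int\left(2|F||F_H|+|F_H|^2\right)d\nu.
\]
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:soft}(1)}

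Assume that $\prk S\leq k$ and set $h:=\|T-S\|$ and $r:=r(T)$. Lemmas \ref{lem:rank} and \ref{lem:stable} give
\begin{align*}
\Psi(2T)&\leq\Psi(2S)+4\sqrt k\,h+4h^2,\\
\Psi(2S)&\leq\Psi(S)+k\log4,\\
\Psi(S)&\leq\Psi(T)+2\sqrt r\,h+h^2.
\end{align*}
By Proposition \ref{prop:lc}, $r\log4\leq\Psi(2T)-\Psi(T)$. Using $4\sqrt k\,h\leq2k+2h^2$ and $2\sqrt r\,h\leq r/3+3h^2$ we get
\[
(\log4-1/3)\,r\leq(\log4+2)\,k+10h^2.
\]
Hence $r\leq4k+10h^2$, and it remains to take the infimum over $S$.\qed

\subsection{A lower bound for the soft rank}

For a matrix $M$ we have $\E|MZ|^4\leq2\|M\|^4$. Applying this in each variable gives $\E|F|^4\leq2^{d-1}\|T\|^4$. Hence
\[
r(T)\geq\E|F|^2e^{-|F|^2}\geq\|T\|^2-2^{d-1}\|T\|^4,
\]
and the right-hand side equals $2^{-d-1}$ when $\|T\|^2=2^{-d}$. By Proposition \ref{prop:lc}, $r(T)\geq2^{-d-1}$ whenever $\|T\|^2\geq2^{-d}$. Formula \ref{eq:slope} thus gives
\begin{equation}\label{eq:norm}
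\Psi(T)\geq2^{-d}\log^+\|T\|.
\end{equation}

\section{From soft rank to partition rank}

We next prove the second item of Theorem \ref{thm:soft}.

\subsection{Preparations}

The first lemma says that the derivative of a rational map is typically not much larger than the map itself, apart from a term of rank one.

\begin{lem}\label{lem:lelong}
Let $G=B/A$, where $A\not\equiv0$ is a polynomial on $\C^n$ and $B\not\equiv0$ is a homogeneous polynomial map of degree at most $D$, with values in a Hermitian space. Denote by $\Pi(z)$ the orthogonal projection onto $G(z)^\perp$. If $z$ is a centered complex Gaussian vector with covariance $\Sigma>0$, then
\[
\E\,\frac{\|\Pi\,\partial G\,\Sigma^{1/2}\|^2}{|G|^2}\leq D.
\]
\end{lem}

\begin{proof}
After a linear change of variables we may assume that $\Sigma=1$. Since $\Pi\,\partial G=\Pi\,\partial B/A$, we may also assume that $A=1$. Set $\phi:=\log(|B|^2+\epsilon)$. Then
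\[
\sum_i\partial_i\bar\partial_i\phi=\frac{\|\partial B\|^2}{|B|^2+\epsilon}-\frac{\sum_i|\langle\partial_iB,B\rangle|^2}{(|B|^2+\epsilon)^2}\geq\frac{\|\Pi\,\partial B\|^2}{|B|^2+\epsilon}.
\]
Gaussian integration by parts and Euler's identity give
\[
\E\sum_i\partial_i\bar\partial_i\phi=\E\sum_iz_i\partial_i\phi\leq D.
\]
Now let $\epsilon\to0$.
\end{proof}

The truncated singular value decomposition does not depend holomorphically on the matrix. We will replace it by a Schur complement with random pivots. Estimates of the following kind are standard in randomized linear algebra \cite{h-m-t}.

\begin{lem}\label{lem:pivot}
Let $J:V\to W$ be a linear map between Hermitian spaces, of rank at least $k$, at distance at most $\tau$ from a map of rank at most $k$. Let $\Omega:\C^k\to V$ and $\Xi:W\to\C^k$ be independent standard complex Gaussian matrices and set
\[
R:=J-J\Omega(\Xi J\Omega)^{-1}\Xi J.
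\]
Then, for $t\geq1$, we have $\|R\|\leq2t^2k^2\tau$ with probability at least $1-4/t$.
\end{lem}

\begin{proof}
If $\Gamma$ is a standard complex Gaussian $k\times k$ matrix, then $\|\Gamma^{-1}\|^2=\sum_i\xi_i^{-1}$. Here $\xi_i$ is the squared distance from the $i$th column to the span of the others, which is a standard exponential variable. By a union bound,
\begin{equation}\label{eq:ginibre}
\PP\left(\|\Gamma^{-1}\|^2>k^2t\right)\leq1/t.
\end{equation}

Let $\pi$ be the orthogonal projection onto the span of the first $k$ right singular vectors of $J$, so that $\|J(1-\pi)\|\leq\tau$. The matrix $\pi\Omega:\C^k\to\pi V$ is Gaussian and independent of $(1-\pi)\Omega$, and
\[
J-J\Omega(\pi\Omega)^{-1}\pi=J(1-\pi)-J(1-\pi)\Omega(\pi\Omega)^{-1}\pi.
\]
Given $\pi\Omega$, the squared norm of this matrix has expectation at most $\tau^2(1+\|(\pi\Omega)^{-1}\|^2)$.

Let $Y$ be the range of $J\Omega$, which almost surely has dimension $k$, and let $J'$ be $J$ followed by the orthogonal projection onto $Y^\perp$. The norm of $J'$ is at most that of the matrix just displayed. By formula \ref{eq:ginibre} and Markov's inequality, $\|J'\|^2\leq t(1+k^2t)\tau^2$ outside an event of probability at most $2/t$.

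Next, $J\Omega(\Xi J\Omega)^{-1}\Xi=(\Xi|_Y)^{-1}\Xi$ is a projection onto $Y$. Hence
\[
R=J'-(\Xi|_Y)^{-1}\Xi J'.
\]
Given $\Omega$, the matrices $\Xi|_Y$ and $\Xi J'$ are independent. The same argument thus gives $\|R\|^2\leq t(1+k^2t)\|J'\|^2$, outside an event of probability at most $2/t$. Altogether $\|R\|\leq t(1+k^2t)\tau\leq2t^2k^2\tau$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:soft}(2)}

Assume that $T\neq0$ and write $r:=r(T)$ and $V_j:=\C^{n_j}$. Set
\[
W_j:=V_1^*\otimes\cdots\otimes V_j^*\otimes V_d^*,\qquad0\leq j\leq d-1.
\]
Denote by $\partial_j$ the holomorphic derivative with respect to $z_j$. It takes $W_{j-1}$-valued maps to maps with values in $\operatorname{Hom}(V_j,W_{j-1})=W_j$, and
\[
\partial_{d-1}\cdots\partial_1F=T.
\]
Call a $W_j$-valued map \emph{split} if it is of the form $U(z)\otimes U'(z)$, where $U$ and $U'$ are rational maps with values in the tensor products of complementary non-empty sets of the factors of $W_j$. By the Leibniz rule, the derivative of a split map is a sum of two split maps.

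Let $\mathcal G_0$ be the set where $|F|^2\leq2dr$ and $\tr(1-\Sigma_j)\leq2dr$ for all $j\leq d-1$. By formula \ref{eq:trace} and Markov's inequality, $\nu(\mathcal G_0)\geq1/2$. Starting from $G_0:=F$, we will construct rational maps $G_j$ with values in $W_j$ and sets $\mathcal G_j\subset\mathcal G_{j-1}$ with the following properties.
\begin{enumerate}
\item[(a)] $G_j=B_j/A_j$, where the polynomial $A_j$ and the polynomial map $B_j$ are homogeneous in each of $z_1,\dots,z_{d-1}$, of degree at most $D_j:=(2k+2)^j$ in each.
\item[(b)] $\partial_j\cdots\partial_1F-G_j$ is a sum of at most $(2^j-1)k$ split maps.
\item[(c)] $\nu(\mathcal G_j)\geq\frac12-\frac j{2d}$, and $|G_j|\leq C_dk^2D_{j-1}^{1/2}|G_{j-1}|$ on $\mathcal G_j$.
\end{enumerate}

Assume that $G_{j-1}$ has been constructed and set $J:=\partial_jG_{j-1}$, a matrix with rational entries. If $J$ has rank at most $k$ over the field of rational functions, then it is a sum of at most $k$ split maps. In this case take $G_j:=0$ and $\mathcal G_j:=\mathcal G_{j-1}$.

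Otherwise $J(z)$ has rank at least $k$ almost everywhere. Apply Lemma \ref{lem:lelong} to the conditional law of $z_j$ under $\nu$, described in Section \ref{sec:complex}. Markov's inequality then shows that
\[
\|\Pi J\Sigma_j^{1/2}\|^2\leq4dD_{j-1}|G_{j-1}|^2
\]
outside a set of $\nu$-measure at most $1/(4d)$.

Let $P$ be the spectral projection of $\Sigma_j$ onto $[1/2,1]$. On $\mathcal G_0$ the rank of $1-P$ is at most $2\tr(1-\Sigma_j)\leq4dr$. Since $1-\Pi$ has rank one, $J-\Pi JP$ has rank at most $4dr+1\leq k$. Moreover, $\|\Pi JP\|^2\leq2\|\Pi J\Sigma_j^{1/2}\|^2$. Thus, at the points of $\mathcal G_{j-1}$ that remain, $J(z)$ lies within
\[
\tau(z):=(8dD_{j-1})^{1/2}|G_{j-1}(z)|
\]
of a matrix of rank at most $k$.

Now apply Lemma \ref{lem:pivot} with $t=16d$ at each such point. By Fubini's theorem there exist constant matrices $\Omega$ and $\Xi$, with $\det(\Xi J\Omega)\not\equiv0$, such that
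\[
G_j:=J-J\Omega(\Xi J\Omega)^{-1}\Xi J
\]
satisfies $|G_j|\leq2t^2k^2\tau$ after removing a further set of measure at most $1/(4d)$. This proves (c).

To check (a), write $J=\tilde B/A_{j-1}^2$, where $\tilde B$ is homogeneous of degree at most $2D_{j-1}$ in each variable. By Cramer's rule,
\[
G_j=\frac{\det(\Xi\tilde B\Omega)\,\tilde B-\tilde B\Omega\operatorname{adj}(\Xi\tilde B\Omega)\,\Xi\tilde B}{A_{j-1}^2\det(\Xi\tilde B\Omega)}.
\]
The numerator and the denominator are homogeneous of degree at most $2D_{j-1}(k+1)=D_j$ in each variable.

In both cases $J-G_j$ is a sum of at most $k$ split maps. Since $2(2^{j-1}-1)k+k=(2^j-1)k$, property (b) follows as well.

Finally, $\mathcal G_{d-1}$ has positive measure. It therefore contains a point $z$ which is not a pole of any of the finitely many rational maps involved. By (b), $T-G_{d-1}(z)$ has partition rank at most $2^{d-1}k$. By (c) and $|G_0(z)|^2\leq2dr\leq k$,
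\[
|G_{d-1}(z)|\leq C_d\,k^{\frac12+2(d-1)+\frac14(d-1)(d-2)}\leq C_dk^{d^2}.\qed
\]

\section{Bias and rank of real forms}

\subsection{Proof of Theorem \ref{thm:main}}

Write $\delta_k:=\delta_k(T)$ and $r_s:=r(e^{s/2}T)$. By Lemma \ref{lem:compare} it is enough to prove the two bounds with $a(T)$ replaced by $\Psi(T)$.

\subsubsection*{The upper bound}
Given $s$, let $k$ be the first index such that $e^s\delta_k^2\leq1$. By Theorem \ref{thm:soft}(1),
\[
r_s\leq10(k+e^s\delta_k^2)\leq10\sum_{l\geq0}\min\{1,e^s\delta_l^2\}\leq20\sum_{l\geq0}\frac{e^s\delta_l^2}{1+e^s\delta_l^2}.
\]
Integrating over $s\leq0$ gives $\Psi(T)\leq20\sum_l\log(1+\delta_l^2)$.

\subsubsection*{The lower bound}
Let $C_d\geq1$ be the constant in Theorem \ref{thm:soft}(2) and set
\[
\rho_k:=\frac{\delta_{2^dk}}{C_dk^{d^2}},\qquad k\geq1.
\]
If $e^{s/2}\rho_k>1$, then $k<4d\,r_s+1$, by that theorem and Lemma \ref{lem:compare}. Hence the number of $k\geq2$ such that $e^{s/2}\rho_k>1$ is at most $4d\,r_s$. Integrating over $s\leq0$ gives
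\[
\sum_{k\geq2}2\log^+\rho_k\leq4d\,\Psi(T).
\]
For $l\geq2^{d+1}$, the $l$th term in the lower bound of Theorem \ref{thm:main} is at most $\log^+\rho_k$, where $k:=\lfloor l/2^d\rfloor$. Each $k$ arises from $2^d$ values of $l$. Each of the remaining $2^{d+1}$ terms is at most $\log^+\|T\|$, which is bounded by $2^d\Psi(T)$ according to formula \ref{eq:norm}.\qed

\subsection{Proof of Corollary \ref{cor:main}}

If $\prk S\leq k$, then $Q(x):=S(x,\dots,x)/d!$ has strength at most $k$ and $D^dQ$ is the symmetrization of $S$. Symmetrization is an orthogonal projection, so $\Delta_k(f)\leq\delta_k(D^df)$.

The terms in the lower bound of Theorem \ref{thm:main} are decreasing. Keeping the first $k+1$ of them gives
\[
a(tD^df)\geq c_d(k+1)\log(|t|/L).
\]
The first inequality in formula \ref{eq:cor} now follows from Lemma \ref{lem:weyl}. If $c_d(k+1)\geq m+2$, then Fourier inversion shows that the density is of class $C^m$, with $m$th derivative bounded by
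\[
\frac1{2\pi}\int_\R|t|^m\min\{1,(L/|t|)^{m+2}\}\,dt\leq L^{m+1}.
\]

For the second inequality consider the polynomial $f^\sharp(x,y):=\nabla f(x)\cdot y$, which also has degree $d$. On the diagonal $y=x$ its leading part is $d$ times that of $f$. Substituting $y=x$ does not increase the strength and multiplies norms by at most $2^{d/2}$. Hence $\Delta_k(f)\leq2^{d/2}\Delta_k(f^\sharp)$. Moreover, if $Y$ is an independent copy of $X$,
\[
e^{-1/2}\,\PP(|\nabla f(X)|\leq\epsilon)\leq\E e^{-|\nabla f(X)|^2/(2\epsilon^2)}=\E e^{if^\sharp(X,Y)/\epsilon}.
\]
It remains to apply the first inequality to $f^\sharp$ and enlarge $C_d$.\qed

\section{Effective superconvergence}

For a non-empty proper subset $I$ of the variables, view $T$ as a matrix $T_I$ with rows indexed by the variables in $I$ and columns by the other ones. Set
\[
q_I(T):=\tr\left((T_I^*T_I)^2\right),\qquad q(T):=\max_Iq_I(T).
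\]
Each $q_I$ is the fourth power of a Schatten norm and, in particular, convex. Theorem \ref{thm:super} will be deduced from the following lower bound for the soft rank.

\begin{prop}\label{prop:super}
For every non-zero complex $d$-linear form $T$,
\[
r(T)\geq2^{-d-4}\min\left\{\|T\|^2,\ \|T\|^4/q(T)\right\}.
\]
\end{prop}

\begin{proof}
We couple a sample $(x_1,\dots,x_{d-1})$ of $\nu$ with independent standard complex Gaussian vectors $g_1,\dots,g_{d-1}$, one variable at a time. Given $x_1,\dots,x_j$, draw an auxiliary sample of $(z_{j+2},\dots,z_{d-1})$ from its conditional law under $\nu$, and let $\Sigma$ be the resulting value of $\Sigma_{j+1}$. Then draw a fresh vector $g_{j+1}$ and set $x_{j+1}:=\Sigma^{1/2}g_{j+1}$. The law of $(x_1,\dots,x_{j+1})$ is the corresponding marginal of $\nu$. By formula \ref{eq:trace}, $\E\tr(1-\Sigma)=r:=r(T)$.

Set $A_j:=T(x_1,\dots,x_j,\cdot)$ and $B_j:=T(g_1,\dots,g_j,\cdot)$. We claim that
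\begin{equation}\label{eq:q}
\E q_I(A_j)\leq2^jq(T),\qquad\E q_I(B_j)\leq2^jq(T)
\end{equation}
for every non-empty proper subset $I$ of $\{j+1,\dots,d\}$. Indeed, for matrices $M_i$ and a standard complex Gaussian vector $g$, Wick's formula gives
\[
\E\tr\left((M^*M)^2\right)=\tr\Big(\big(\textstyle\sum M_i^*M_i\big)^2\Big)+\tr\Big(\big(\textstyle\sum M_iM_i^*\big)^2\Big),\qquad M:=\sum g_iM_i.
\]
Thus $\E q_I(B_{j+1})=\E\left(q_I(B_j)+q_{I\cup\{j+1\}}(B_j)\right)$. Since $\Sigma\leq1$, the vector $g_{j+1}$ has the law of $x_{j+1}$ plus a conditionally independent centered Gaussian vector. By convexity, the same relation therefore holds for $A_{j+1}$, with $\leq$ in place of equality. The claim follows by induction.

Now set $Q_j:=\E\langle A_j,B_j\rangle$. Then $Q_0=\|T\|^2$ and $|Q_{d-1}|\leq\sqrt r\,\|T\|$. For $j\leq d-2$, view $A_j$ and $B_j$ as linear maps in the variable $z_{j+1}$. Integrating over $g_{j+1}$ gives
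\[
Q_j-Q_{j+1}=\E\tr\left(B_j^*A_j(1-\Sigma^{1/2})\right).
\]
We have $\|1-\Sigma^{1/2}\|^2\leq\tr(1-\Sigma)$. By H\"older's inequality for Schatten norms and formula \ref{eq:q}, $\E\|B_j^*A_j\|^2\leq2^jq(T)$. Hence $|Q_j-Q_{j+1}|\leq(2^jq(T)r)^{1/2}$. Summing over $j$ gives
\[
\|T\|^2\leq\sqrt r\,\|T\|+2^{d/2+1}\sqrt{q(T)\,r}.
\]
One of the two terms on the right is at least $\|T\|^2/2$, which proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:super}}

Set $u:=D^df/\sqrt{d!}$, so that $\|u\|^2=\E f_d^2=1$. The variable $f_d$ is the multiple Wiener integral of the symmetric kernel $h:=u/\sqrt{d!}$. Its fourth cumulant is given by the standard formula \cite[Section 5.2]{n-pe}
\[
\kappa=\sum_{p=1}^{d-1}d!^2\binom dp^2\left(\|h\otimes_ph\|^2+\binom{2d-2p}{d-p}\|h\,\tilde\otimes_p\,h\|^2\right),
\]
where $\otimes_p$ denotes the contraction of $p$ indices and $\tilde\otimes_p$ its symmetrization. If $|I|=p$, then $q_I(u)=d!^2\|h\otimes_ph\|^2$. Hence $0<q(u)\leq\kappa$.

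By Proposition \ref{prop:super}, $r(\sqrt x\,u)\geq2^{-d-4}x/(1+\kappa x)$ for $x>0$. Formula \ref{eq:slope} then gives
\[
\Psi(\lambda u)\geq2^{-d-4}\kappa^{-1}\log(1+\kappa\lambda^2).
\]
Take $\lambda=\sqrt{d!}\,|t|$ and apply Lemmas \ref{lem:weyl} and \ref{lem:compare}. This yields the stated bound, and the smoothness of the density follows by Fourier inversion.\qed

\medskip
Since the bound does not involve the number of variables, it extends by approximation to any finite sum of Wiener chaoses.

\subsection{Optimality}\label{sec:sharp}

Consider $f:=m^{-1/2}\sum_{j=1}^mx_{j1}\cdots x_{jd}$. Then $f(X)=f_d$ and $\kappa=(3^d-3)/m$. Integrating out two variables in each product and applying Jensen's inequality gives
\[
\E e^{itf(X)}\geq(1+t^2/m)^{-m/2}\geq(1+\kappa t^2)^{-(3^d-3)/(2\kappa)}.
\]
Thus $c_d$ cannot be replaced by a constant larger than $(3^d-3)/2$.

\subsubsection*{Concluding speculations}

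The dependence on the rank and on the frequency in Theorem \ref{thm:main} is optimal, up to constants depending on $d$. The factor $(k+1)^{d^2}$ is not. It comes from the random pivots and from the growth of the degrees $D_j$. When $d=2$ the soft rank is comparable to
\[
\min_{k\geq0}\left(k+\delta^{\C}_k(T)^2\right),
\]
and Theorem \ref{thm:soft}(1) gives one half of this comparison for all $d$. Does the other half also hold, with a constant only depending on $d$? If so, formula \ref{eq:slope} would determine $a(T)$ up to a constant factor.

\end{document}
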